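\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\col}{\mathcal{C}}
\newcommand{\de}{\partial}
\newcommand{\ff}{\mathrm{I\!I}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\begin{document}
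\title[Mean curvature flow with nonincreasing genus]{Mean curvature flow of surfaces with nonincreasing genus in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mean curvature flow of a closed oriented immersed surface, in Euclidean space or in a closed Riemannian manifold of any dimension, can be continued through all its singularities without losing control of the topology. The continuation is an integral Brakke flow which transports the homology cycle of the surface. At almost every time it is a $W^{2,2}$ branched conformal immersion of a closed Riemann surface, whose genus is nonincreasing in time. All its tangent flows are smooth branched self-shrinkers, and along a sequence of times tending to infinity it converges to a (possibly empty) branched minimal surface.

The flow is a limit of discrete flows of smooth immersions of a fixed surface. Their compactness rests on a lower bound for the area, localized in the domain, which we adapt from Pigati's treatment of the viscosity method for min-max minimal surfaces.
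\end{abstract}

\maketitle

\section{Introduction}

\subsection{Weak mean curvature flows and topology}

A closed surface moving by mean curvature usually becomes singular in finite time, and much of the theory is concerned with what happens next. Brakke \cite{brakke} introduced weak solutions in the class of varifolds, in any dimension and codimension. His definition is an inequality, which allows a solution to vanish at will. Ilmanen \cite{ilm.ell} remedied this by constructing Brakke flows which carry a continuously moving cycle. For partitions, see the works of Kim--Tonegawa \cite{kt} and Stuvard--Tonegawa \cite{stuton}.

These constructions say nothing about the topology of the moving surface. This is a real loss, since in dimension two the genus governs the analysis: by Gauss--Bonnet, a genus bound upgrades the natural $L^2$ bound on the mean curvature to an $L^2$ bound on the full curvature. In this way Ilmanen \cite{ilm.sing} proved that, at the \emph{first} singular time, the blow-ups of a surface in $\R^m$ are smooth branched self-shrinkers. One is led to the following problem.

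\begin{question}
Can the mean curvature flow of a closed immersed surface always be continued for all time as a Brakke flow, carrying a continuously moving cycle, whose time slices are branched surfaces of nonincreasing genus?
\end{question}

The continuation has to be chosen, since Chen \cite{chen} recently found closed Brakke flows, smooth except at one time, whose genus increases.

For \emph{embedded} surfaces in $\R^3$ there is now a very precise theory. We refer to the proof of the multiplicity one conjecture by Bamler--Kleiner \cite{bk}, to the work of Chodosh--Choi--Schulze on generic flows \cite{ccs}, and to White's theorem \cite{white.genus} that the genus decreases when all singularities are spherical or cylindrical, of multiplicity one. This theory depends on the avoidance principle, which fails for immersed surfaces and in higher codimension.

In those settings the question has, to our knowledge, remained open, even if one only asks that the genus stay finite. Particular singularities can be crossed, such as the Lagrangian neck pinches studied by Lotay--Schulze--Sz\'ekelyhidi \cite{lss}. The higher order approximations proposed by De Giorgi keep the domain fixed, and Bellettini--Mantegazza--Novaga \cite{bmn} proved their convergence before the first singular time. Rupflin--Topping \cite{rt} obtained a global flow with controlled topology, but for a different equation.

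The min-max theory of minimal surfaces met the same difficulty. There it was overcome by Rivi\`ere's viscosity method \cite{riv.minmax}, which works with immersions of a fixed surface and lets the topology change only in the limit. In his extension to free boundaries, Pigati \cite{pigati} showed that smooth \emph{almost} critical immersions are enough, and that it suffices to test them against ambient vector fields, on arbitrary open pieces of the domain. His central estimate carries a lower bound for the area from a microscopic scale to the macroscopic one. It loses a logarithm, and it is needed only at the points where the error terms obey a maximal bound. We use this idea to answer the question affirmatively for oriented surfaces.

\subsection{Main results}

Let $\M^m$ be a closed connected Riemannian manifold or $\R^m$, with $m\ge3$. Closed surfaces may be disconnected or empty, and their \emph{genus} is the sum of the genera of the components. For a Lipschitz map $\Phi$ from a closed oriented surface to $\M$, we write $\nu_\Phi$ for the area measure on the domain and we set
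\[
\mu_\Phi:=\Phi_*\nu_\Phi,\qquad T_\Phi(\omega):=\int\Phi^*\omega .
\]
The time slices of our flow belong to the following class, familiar from the theory of the Willmore functional \cite{ms,kl,cl}.

\begin{definition}\label{wbi}
A \emph{weak branched immersion} is a weakly conformal map $\Psi\in W^{2,2}\cap W^{1,\infty}(S,\M)$, defined on a closed Riemann surface $S$, with two further properties. Its Gauss map is $W^{1,2}$. In a conformal coordinate $z$ centered at any point, $|\nabla\Psi|=|z|^be^\lambda$ near $0$, for an integer $b\ge0$ and some $\lambda\in C^0\cap W^{1,2}$.
\end{definition}

Such a map has finitely many branch points and a mean curvature $H_\Psi\in L^2(\nu_\Psi)$. The measure $\mu_\Psi$ is the weight of an integral varifold with mean curvature in $L^2$.

\begin{thm}\label{main}
Let $\Phi_0$ be a smooth immersion into $\M$ of a closed oriented surface of genus $\gamma_0$. There exist Radon measures $\mu_t$ and integral $2$-cycles $T_t$ with $\|T_t\|\le\mu_t$, for $t\ge0$, which are induced by the classical mean curvature flow of $\Phi_0$ as long as it exists and which have the following properties.
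\begin{enumerate}[label=\upshape(\roman*)]
\item There is a nonincreasing function $\gamma:[0,\infty)\to\{0,\dots,\gamma_0\}$ such that, for a.e.\ $t$, we have $(\mu_t,T_t)=(\mu_{\Psi_t},T_{\Psi_t})$ for a weak branched immersion $\Psi_t$ of a closed surface of genus $\gamma(t)$.
\item The family $(\mu_t)$ is an integral Brakke flow: denoting by $H_t$ its mean curvature,
\[
\mu_t(\phi)-\mu_s(\phi)\le\int_s^t\!\int\big(-\phi|H_\tau|^2+\langle\nabla\phi,H_\tau\rangle\big)\,d\mu_\tau\,d\tau
\]
for all $0\le s\le t$ and all nonnegative $\phi\in C^2(\M)$.
\item The cycle $T_t$ moves with velocity $H_t$: for all $0\le s\le t$ and all smooth $2$-forms $\omega$,
\[
T_t(\omega)-T_s(\omega)=\int_s^tT_\tau(\iota_{H_\tau}d\omega)\,d\tau .
\]
\end{enumerate}
\end{thm}

\begin{rmk}
By (iii), $T_t$ is weakly continuous in $t$, so the flow cannot vanish arbitrarily. If $\mu_{\Psi_t}$ is the area measure of a smooth embedded surface, then $\Psi_t$ is a conformal diffeomorphism onto it and $\gamma(t)$ is its usual genus. Brakke's inequality for time-dependent test functions follows from (ii) by subdividing $[s,t]$.
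\end{rmk}

\begin{rmk}
The Gauss--Bonnet formula for weak branched immersions \cite{kl} gives $\int K\ge2\pi\chi(S)$. By the Gauss equation, the second fundamental form then satisfies
\[
\int|\ff^{\Psi_t}|^2\,d\nu_{\Psi_t}\le\int|H_t|^2\,d\mu_t+8\pi\gamma_0+C(\M)\mu_t(\M),
\]
and the right-hand side is locally integrable in $t\in[0,\infty)$.
\end{rmk}

We approximate the flow by discrete flows of smooth immersions. Given an immersion $\Phi$ and a time step $h>0$, let $v$ be the section of $\Phi^*T\M$ solving
\begin{equation}\label{v.def}
v+h\nabla^*\nabla v=H_\Phi,\qquad\text{and set}\qquad
\D_h(\Phi):=\int\Big(|v|^2+\frac h2|\nabla v|^2\Big)\,d\nu_\Phi .
\end{equation}
Moving $\Phi$ by $hv$ is, in $\R^m$, the time discretization used in Dziuk's algorithm \cite{dziuk}, which is known to decrease the area \cite{bansch}.

In \cite{pigati}, the area bound at the microscopic scale comes from a curvature penalization. We enforce it instead by a second operation, which reduces the area whenever the \emph{collapsed set}
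\[
\col_h(\Phi):=\{x:\nu_\Phi(B^\Phi_h(x))<c_0h^2\}
\]
is too large. Here $B_h^\Phi(x)$ is the intrinsic ball and $c_0>0$ is a small constant. The alternation of a smoothed motion with small area-reducing deformations goes back to Brakke \cite{brakke}. Both our operations are performed on the domain, and this is what allows us to keep a parametrization in the limit.

In the next statement $\Pi_k$ and $\Pi$ denote oriented tangent planes, and $\M$ is closed.

\begin{thm}\label{cpt}
Let $\Sigma$ be a closed connected oriented surface of genus $\gamma$, let $h_k\to0$, and let $\Phi_k:\Sigma\to\M$ be smooth immersions. Write $\nu_k:=\nu_{\Phi_k}$, let $v_k$ be given by \eqref{v.def} with $h=h_k$, and assume that
\[
\sup_k\big(\area(\Phi_k)+\D_{h_k}(\Phi_k)\big)<\infty,\qquad\nu_k(\col_{h_k}(\Phi_k))\to0 .
\]
Then there is a weak branched immersion $\Psi:S\to\M$, with $S$ of genus at most $\gamma$, such that along a subsequence
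\begin{align}
\int F(\Phi_k,\Pi_k)\,d\nu_k&\to\int F(\Psi,\Pi)\,d\nu_\Psi,\label{c1}\\
\int\langle X(\Phi_k,\Pi_k),v_k\rangle\,d\nu_k&\to\int\langle X(\Psi,\Pi),H_\Psi\rangle\,d\nu_\Psi,\label{c2}\\
\liminf_{k\to\infty}\int\phi(\Phi_k)|v_k|^2\,d\nu_k&\ge\int\phi(\Psi)|H_\Psi|^2\,d\nu_\Psi\label{c3}
\end{align}
for all continuous $F(p,\Pi)\in\R$, $X(p,\Pi)\in T_p\M$ and $\phi(p)\ge0$.
\end{thm}

The first part of the following corollary extends Ilmanen's theorem to all singular times.

\begin{corollary}\label{cor}
The flow in Theorem \ref{main} can be chosen with two further properties.
\begin{enumerate}[label=\upshape(\alph*)]
\item For every tangent flow at a positive time, and every $R>0$, the slice at time $-1$ is induced in $B_R$ by a proper, smooth, branched conformal immersion of a surface of genus at most $\gamma_0$, satisfying $H+y^\perp/2=0$.
\item Along a sequence $t_j\to\infty$ we have $(\mu_{t_j},T_{t_j})\to(\mu_\Psi,T_\Psi)$, where $\Psi$ is a smooth branched minimal immersion of a closed (possibly empty) surface of genus at most $\lim_{t\to\infty}\gamma(t)$.
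\end{enumerate}
\end{corollary}

\begin{rmk}
We do not prove that the flow is unique. Nor do we prove that it is smooth almost everywhere: Brakke's regularity theorem does not apply where several sheets coincide.
\end{rmk}

\subsection{Organization of the paper}
\begin{itemize}[leftmargin=*]
\item Section \ref{scheme.sec} defines the discrete flow and proves its energy inequalities;
\item Section \ref{limit.sec} deduces Theorem \ref{main} from Theorem \ref{cpt};
\item Section \ref{lower.sec} contains the lower bound for the area;
\item Section \ref{disk.sec} shows strong convergence on conformal disks with little mean curvature;
\item Section \ref{deg.sec} handles degeneration and concentration, and proves Theorem \ref{cpt} up to a regularity statement;
\item Section \ref{reg.sec} proves this statement and Corollary \ref{cor}.
\end{itemize}

\section{A discrete flow of immersions}\label{scheme.sec}

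We assume that $\M$ is closed and isometrically embedded in $\R^Q$. We also assume $m\ge4$, so that immersions of a surface are $C^1$-dense among smooth maps. The other cases are reduced to this one at the end of Section \ref{limit.sec}. In this section $C$ depends only on $\M$, and $h$ is small in terms of $\M$.

Let $\Phi:\Sigma\to\M$ be an immersion. We use the induced metric on $\Sigma$, and $\{e_1,e_2\}$ is a positive orthonormal basis. With $w:=hv$, equation \eqref{v.def} says that
\begin{equation}\label{weak}
\int\big(\langle v,\xi\rangle+\langle d\Phi+\nabla w,\nabla\xi\rangle\big)\,d\nu_\Phi=0
\end{equation}
for all sections $\xi$ of $\Phi^*T\M$. For a function $\phi\ge0$ and a $2$-form $\omega$ on $\M$, we set
\[
b(\Phi,\phi):=\int\big(-\phi|v|^2+\langle\nabla^\perp\phi,v\rangle\big)\,d\nu_\Phi,\qquad
c(\Phi,\omega):=\int d\omega(v,\Phi_*e_1,\Phi_*e_2)\,d\nu_\Phi .
\]
Here $\nabla^\top\phi$ and $\nabla^\perp\phi$ denote the parts of $\nabla\phi$ tangent and normal to the surface, and composition with $\Phi$ is understood.

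\begin{proposition}\label{step}
Given an immersion $\Phi$ and $\eta>0$, there is an immersion $\Phi':\Sigma\to\M$ such that, with $\D:=\D_h(\Phi)$, for all $\phi\ge0$ and all $\omega$,
\begin{align*}
\area(\Phi')&\le\area(\Phi)-\tfrac12h\D+\eta,\\
\mu_{\Phi'}(\phi)-\mu_\Phi(\phi)-hb(\Phi,\phi)&\le(Ch^{3/2}\D+\eta)\|\phi\|_{C^2},\\
|T_{\Phi'}(\omega)-T_\Phi(\omega)-hc(\Phi,\omega)|&\le(Ch^{3/2}\D+\eta)\|\omega\|_{C^2}.
\end{align*}
\end{proposition}

\begin{proof}
All integrals are taken with respect to $\nu_\Phi$. By definition, $\int|w|^2\le h^2\D$ and $\int|\nabla w|^2\le2h\D$. The section $\xi:=|w|^2w$ has $\langle\nabla w,\nabla\xi\rangle\ge|w|^2|\nabla w|^2$ and $|\nabla\xi|\le3|w|^2|\nabla w|$. Since $|d\Phi|^2=2$, inserting it in \eqref{weak} and using Cauchy--Schwarz we get $\int|w|^2|\nabla w|^2\le18\int|w|^2$. Hence, by Cauchy--Schwarz again,
\begin{equation}\label{err}
\int e\le Ch^{3/2}\D,\qquad\text{where}\quad e:=|w|^2(1+|\nabla w|^2)+|w||\nabla w|(1+|\nabla w|).
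\end{equation}

Fix $\chi\in C^\infty_c([0,\infty))$ equal to $1$ near $0$, and let $\Phi_s:=\exp_\Phi(\chi(s|w|)sw)$ for $0\le s\le1$. We have $|d\Phi_s|\le C(1+|\nabla w|)$ and
\begin{align*}
|d\Phi_1|^2&=|d\Phi+\nabla w|^2+O\big(|w|^2(1+|\nabla w|^2)\big),\\
\phi(\Phi_1)&=\phi+\langle\nabla\phi,w\rangle+O(|w|^2),
\end{align*}
where we normalize $\|\phi\|_{C^2}\le1$. The first expansion is the usual estimate for Jacobi fields where $w$ is small, and it is trivial elsewhere. Since
\[
\tfrac12|d\Phi+\nabla w|^2=1+\langle d\Phi+\nabla w,\nabla w\rangle-\tfrac12|\nabla w|^2
\]
and the Jacobian of $\Phi_1$ is at most $\frac12|d\Phi_1|^2$, we obtain
\[
\mu_{\Phi_1}(\phi)\le\int\Big(\phi+\langle\nabla\phi,w\rangle+\phi\langle d\Phi+\nabla w,\nabla w\rangle-\frac\phi2|\nabla w|^2+Ce\Big).
\]
Taking $\xi:=\phi w$ in \eqref{weak} gives
\[
\int\phi\langle d\Phi+\nabla w,\nabla w\rangle\le\int\big(-h\phi|v|^2-\langle\nabla^\top\phi,w\rangle+Ce\big).
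\]
Together with \eqref{err}, this yields the second inequality for $\Phi_1$, with $\eta=0$. For $\phi=1$, keeping the term $-\frac12|\nabla w|^2$, we get $\area(\Phi_1)\le\area(\Phi)-h\D+Ch^{3/2}\D$, which gives the first one.

By the homotopy formula,
\[
T_{\Phi_1}(\omega)-T_\Phi(\omega)=\int_0^1\!\int d\omega(\de_s\Phi_s,d\Phi_s[e_1],d\Phi_s[e_2])\,d\nu_\Phi\,ds .
\]
In $\R^Q$ we have $|\de_s\Phi_s|\le C|w|$, $|\de_s\Phi_s-w|\le C|w|^2$ and $|d\Phi_s-d\Phi|\le C(|w|+|\nabla w|)$. So the integrand differs from $d\omega(w,\Phi_*e_1,\Phi_*e_2)$ by at most $C\|\omega\|_{C^2}e$, and the third inequality holds for $\Phi_1$ as well. We take for $\Phi'$ an immersion sufficiently $C^1$-close to $\Phi_1$.
\end{proof}

The next proposition fixes the constant $c_0\in(0,1)$.

\begin{proposition}\label{surgery}
If $c_0$ is small enough and $\nu_\Phi(\col_h(\Phi))>0$, there is an immersion $\Phi':\Sigma\to\M$ such that $\delta:=\area(\Phi)-\area(\Phi')\ge C^{-1}\nu_\Phi(\col_h(\Phi))$ and, for all $\phi\ge0$ and all $\omega$,
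\[
\mu_{\Phi'}(\phi)-\mu_\Phi(\phi)\le Ch\delta\|\phi\|_{C^1},\qquad|T_{\Phi'}(\omega)-T_\Phi(\omega)|\le Ch\delta\|\omega\|_{C^1}.
\]
\end{proposition}

\begin{proof}
For $x\in\col_h(\Phi)$, let $\rho(x)\le h$ be the infimum of the radii $\rho$ with $\nu_\Phi(B_\rho^\Phi(x))<c_0\rho^2$. Then $\nu_\Phi(B^\Phi_r(x))\ge c_0r^2$ for $r\le\rho(x)$, with equality at $r=\rho(x)$. As $\Sigma$ is compact and $c_0<\pi$, the function $\rho$ has a positive lower bound. Vitali's lemma gives finitely many points $x_i$, with $\rho_i:=\rho(x_i)$, such that the balls $B^\Phi_{\rho_i/5}(x_i)$ are disjoint and the balls $B^\Phi_{\rho_i}(x_i)$ cover $\col_h(\Phi)$. In particular $\nu_\Phi(\col_h(\Phi))\le c_0\sum_i\rho_i^2$.

The coarea formula, applied to a smoothing of the distance from $x_i$, gives a smooth domain $\Omega_i$ with
\[
B^\Phi_{\rho_i/20}(x_i)\subseteq\Omega_i\Subset B^\Phi_{\rho_i/5}(x_i),\qquad\operatorname{length}(\de\Omega_i)\le Cc_0\rho_i .
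\]
Its area $a_i$ is at least $c_0\rho_i^2/400$. We redefine $\Phi$ on $\Omega_i$, using normal coordinates centered at $\Phi(x_i)$. On a collar of each boundary curve we contract the curve linearly to one of its points. On a second collar we move this point to $\Phi(x_i)$ along a segment. On the rest of $\Omega_i$ the new map is constant.

Only the first collars have positive area, and their total area is at most $Cc_0^2\rho_i^2\le a_i/2$ for small $c_0$. So the area drops by at least $\sum_ia_i/2$. The old and the new image of $\Omega_i$ lie in a ball of radius $h$, where $\phi$ oscillates by at most $2h\|\phi\|_{C^1}$. Their difference is a cycle of mass at most $2a_i$, which bounds a cone of mass at most $Cha_i$. The three estimates follow for the new Lipschitz map. They persist, with a larger $C$, for an immersion close to it in $C^0\cap W^{1,2}$.
\end{proof}

We can now define the discrete flow, starting from an immersion of area at most $A$. For $j=0,1,\dots$ we proceed as follows. We apply Proposition \ref{surgery} repeatedly, until the collapsed set has area at most $h$. This takes finitely many repetitions, as each one lowers the area by at least $h/C$. We call the resulting immersion $\Phi^h(t)$, for $t\in[jh,(j+1)h)$. Then we apply Proposition \ref{step} to it, with $\eta:=2^{-j}h$, and pass to $j+1$.

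Summing the estimates for the area, we find
\begin{equation}\label{apriori}
\area(\Phi^h(t))\le A+2h,\qquad\int_0^\infty\D_h(\Phi^h(t))\,dt\le2A+4h,
\end{equation}
and the numbers $\delta$ from Proposition \ref{surgery} add up to at most $A+2h$. Let $\mu^h_t$ and $T^h_t$ be induced by $\Phi^h(t)$, and let $[t]:=h\lfloor t/h\rfloor$. For $s\le t$ we obtain
\begin{align}
\mu_t^h(\phi)-\mu_s^h(\phi)-\int_{[s]}^{[t]}b(\Phi^h(\tau),\phi)\,d\tau&\le C(A+1)\sqrt h\,\|\phi\|_{C^2},\label{d1}\\
\Big|T_t^h(\omega)-T_s^h(\omega)-\int_{[s]}^{[t]}c(\Phi^h(\tau),\omega)\,d\tau\Big|&\le C(A+1)\sqrt h\,\|\omega\|_{C^2}.\label{d2}
\end{align}
When $s=0$, these also hold with $\mu_0^h$ and $T_0^h$ replaced by the measure and the cycle of the starting immersion.

\section{Passage to the limit}\label{limit.sec}

In this section we take Theorem \ref{cpt} for granted. We first check that overlapping sheets have the same mean curvature.

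\begin{lemma}\label{local}
If $\Psi$ is a weak branched immersion and $H$ is the mean curvature of the integral varifold with weight $\mu_\Psi$, then $H_\Psi=H\circ\Psi$ a.e.
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection of $\R^Q$ onto the tangent plane of $\Psi$. The mean curvature of $\Psi$ in $\R^Q$ is $\sum_i(\de_{e_i}P)\Psi_*e_i$. Up to a null set, $S$ is a countable union of sets on which $\Psi$ is bi-Lipschitz and the $W^{1,2}$ map $P$ is Lipschitz. On the intersection of the images of two such sets, the two fields of tangent planes agree a.e., and hence so do their approximate tangential derivatives. Thus $H_\Psi=H\circ\Psi$ for some vector field $H$ on the image. The first variation formula for $\Psi$ identifies $H$ with the mean curvature of the varifold.
\end{proof}

Let $\PP_\gamma$ be the set of weak limits of sequences $(\mu_{\Phi_k},T_{\Phi_k})$, where the $\Phi_k$ are immersions of the connected surface of genus $\gamma$. It is sequentially closed. It contains $(\mu_\Psi,T_\Psi)$ for every Lipschitz map $\Psi$ from a closed oriented surface of genus at most $\gamma$. Indeed, we can make $\Psi$ constant on a few tiny disks, join the components and add the missing handles with tubes mapped to curves, and then approximate by immersions.

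\begin{proposition}\label{flow}
Every $(\mu_0,T_0)\in\PP_\gamma$ is the initial value of a family $(\mu_t,T_t)$ of measures and integral cycles, with $\|T_t\|\le\mu_t$, which satisfies \textup{(ii)} and \textup{(iii)} of Theorem \ref{main} and is induced, for a.e.\ $t$, by a weak branched immersion of genus at most $\gamma$.
\end{proposition}

\begin{proof}
Take $h_k\to0$ and run the discrete flow from immersions converging to $(\mu_0,T_0)$. Fix $\phi$ and $\omega$, and abbreviate
\[
b_k(t):=b(\Phi^{h_k}(t),\phi),\qquad c_k(t):=c(\Phi^{h_k}(t),\omega),\qquad d_k(t):=\D_{h_k}(\Phi^{h_k}(t)).
\]
Since $|\nabla\phi|^2\le2\phi\|\nabla^2\phi\|_{L^\infty}$, we have $b_k\le C_\phi$. Also $|c_k|\le C_\omega\sqrt{d_k}$, and $d_k$ is bounded in $L^1$ by \eqref{apriori}.

By \eqref{d1} and \eqref{d2}, up to errors tending uniformly to $0$, the functions $\mu_t^{h_k}(\phi)-C_\phi t$ are nonincreasing and the functions $T_t^{h_k}(\omega)$ are uniformly H\"older. The theorems of Helly and Arzel\`a--Ascoli give a subsequence such that $(\mu_t^{h_k},T_t^{h_k})\to(\mu_t,T_t)$ for every $t>0$. The cycle $T_t$ is integral by the Federer--Fleming theorem, and $\|T_t\|\le\mu_t$.

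By Fatou's lemma, $\liminf_kd_k(t)<\infty$ for a.e.\ $t$. At such a time, Theorem \ref{cpt} applies to every subsequence along which $d_k(t)$ is bounded, and \eqref{c1} shows that its limit $\Psi$ induces $(\mu_t,T_t)$. By \eqref{c2}, \eqref{c3} and Lemma \ref{local}, along every such subsequence
\begin{align*}
\limsup_kb_k(t)&\le b(t):=\int\big(-\phi|H_t|^2+\langle\nabla\phi,H_t\rangle\big)\,d\mu_t,\\
\lim_kc_k(t)&=c(t):=T_t(\iota_{H_t}d\omega).
\end{align*}
Here we used that $H_\Psi$ is normal. The right-hand sides do not depend on the subsequence, and they are measurable in $t$, being Borel functions of $(\mu_t,T_t)$.

Fix $\epsilon>0$. The functions $b_k-\epsilon d_k$ and $\pm c_k-\epsilon d_k$ are uniformly bounded above, and they tend to $-\infty$ along any subsequence with $d_k(t)\to\infty$. Therefore, for a.e.\ $t$ and along the whole sequence,
\[
\limsup_k(b_k-\epsilon d_k)(t)\le b(t),\qquad\limsup_k(\pm c_k-\epsilon d_k)(t)\le\pm c(t).
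\]
Applying Fatou's lemma in \eqref{d1} and \eqref{d2}, we obtain (ii) and (iii) up to an error $\epsilon\sup_k\int d_k$. We conclude by letting $\epsilon\to0$.
\end{proof}

A handle which is invisible in the limit could still reappear later. We prevent this by restarting the flow.

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on $\gamma$ that every pair in $\PP_\gamma$ is the initial value of a flow satisfying (i)--(iii), with $\gamma(t)\le\gamma$. Consider the flow given by Proposition \ref{flow}. If $\gamma=0$, or if no slice belongs to $\PP_{\gamma-1}$, then its parametrizations have genus exactly $\gamma$ and we are done.

Otherwise, let $t_1$ be the infimum of the times at which the slice belongs to $\PP_{\gamma-1}$. Before $t_1$ the genus is exactly $\gamma$. Along a minimizing sequence of times, the slices subconverge to a pair $(\mu^+,T^+)\in\PP_{\gamma-1}$. By (ii) and (iii), we have $\mu^+\le\mu_{t_1}$ and $T^+=T_{t_1}$. For $t>t_1$ we use the flow starting from $(\mu^+,T^+)$ given by the inductive hypothesis. The concatenation satisfies (i)--(iii).

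Now let $[0,t_*)$ be the maximal interval of the classical flow of $\Phi_0$, on which (i)--(iii) hold. If $t_*<\infty$, then (ii) and (iii) show that the slices converge as $t\to t_*$. The limit lies in $\PP_{\gamma_0}$ and we continue from it as above.

It remains to remove the assumptions on $\M$. Suppose that $\phi\ge0$ satisfies $\nabla^2\phi\ge-C\phi$ and $\mu_0(\phi)=0$. Since $\int\langle\nabla\phi,H_t\rangle\,d\mu_t=-\int\dive_\Pi\nabla\phi\,d\mu_t$, property (ii) and Gronwall's lemma give $\mu_t(\phi)=0$ for all $t$.

If $\M$ is closed and $m=3$, we work in $\M\times(\R/2\pi\mathbb Z)$ and take $\phi(p,y):=1-\cos y$. The flow then stays in the totally geodesic slice $\M\times\{0\}$. If $\M=\R^m$, we place a closed ball containing the surface in a large flat torus. We take $\phi$ vanishing exactly on this ball and convex near it, so that the flow stays in the ball.
\end{proof}

\section{A lower bound for the area on subdomains}\label{lower.sec}

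We turn to Theorem \ref{cpt}. From now on balls are taken in $\R^Q$. Given $\xi\in W^{1,2}(\Sigma,\R^Q)$, we apply \eqref{weak} to its projection on $T\M$ and find
\begin{equation}\label{ext}
\int\big(\langle d\Phi+G,d\xi\rangle+\langle f,\xi\rangle\big)\,d\nu_\Phi=0,
\end{equation}
where, denoting by $\ff^\M$ the second fundamental form of $\M\subset\R^Q$,
\[
G:=h\nabla v,\qquad f:=v+\sum_i\ff^\M(\Phi_*e_i,\Phi_*e_i+G[e_i]).
\]
For the sequence in Theorem \ref{cpt}, we therefore have
\begin{equation}\label{fg}
\sup_k\int\big(|f_k|^2+h_k^{-1}|G_k|^2\big)\,d\nu_k<\infty .
\end{equation}

The following estimate and its proof are modeled on \cite[Section 4]{pigati}.

\begin{proposition}\label{mono}
There is $c_1>0$ with the following property. Let $U\subseteq\Sigma$ be open, let $x\in U\setminus\col_h(\Phi)$ and $p:=\Phi(x)$, and set
\[
\mu:=(\Phi|_U)_*\nu_\Phi,\qquad\lambda:=(\Phi|_U)_*\big((|f|+h^{-1/2}|G|)\,\nu_\Phi\big).
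\]
Assume that $h\le r\le1$, that $B_r(p)\cap\Phi(\de U)=\emptyset$, and that
\begin{equation}\label{maximal}
\lambda(B_s(p))\le K\mu(B_s(p))\quad\text{for all }0<s\le1 .
\end{equation}
If $K(r+\sqrt h\log h^{-1})\le c_1$, then $\mu(B_r(p))\ge c_0r^2/8$.
\end{proposition}

\begin{proof}
The ball $B_h^\Phi(x)$ is connected and is mapped into $B_h(p)$, so it misses $\de U$ and lies in $U$. Hence $\mu(B_h(p))\ge c_0h^2$. Let $\bar s$ be the largest $s\in[h,r]$ such that $\mu(B_s(p))\ge c_0s^2$. If $\bar s\ge r/2$ there is nothing to prove, so we assume the opposite.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We set
\[
I(s):=s^{-2}\int\chi(|y-p|/s)\,d\mu(y),\qquad X_s(y):=\chi(|y-p|/s)(y-p).
\]
For every $2$-plane $\Pi$ we have $\dive_\Pi X_s\ge2\chi+s^{-1}|y-p|\chi'$, and so
\[
I'(s)\ge-s^{-3}\int_U\dive_\Pi X_s\,d\nu_\Phi .
\]
For $s<r$, the map equal to $X_s(\Phi)$ on $U$ and to $0$ elsewhere is smooth. Using it in \eqref{ext}, we see that the last integral is at most $C(s+\sqrt h)\lambda(B_s(p))$. By \eqref{maximal} and the choice of $\bar s$,
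\[
I'(s)\ge-CKc_0(1+\sqrt h/s)\quad\text{for }2\bar s<s<r .
\]
Since $I(2\bar s)\ge c_0/4$, integration gives $r^{-2}\mu(B_r(p))\ge I(r)\ge c_0/4-Cc_0c_1$. This is at least $c_0/8$ for small $c_1$.
\end{proof}

Let $\epsilon_0$ be the constant of Lemma \ref{vfd} for $\theta_0:=c_0/(8\pi)$, and let $\alpha_k:=|f_k|^2\nu_k$.

\begin{corollary}\label{quant}
Let $U_k\subseteq\Sigma$ be open sets with $\alpha_k(U_k)\le\epsilon_0$. Let $\Gamma$ be a compact set, each of whose neighborhoods eventually contains $\Phi_k(\de U_k)$. Let $\mu$ be a subsequential limit of $\mu_k:=(\Phi_k|_{U_k})_*\nu_k$.
\begin{enumerate}[label=\upshape(\alph*)]
\item If $\Gamma\subseteq\bar B_s(p)$, then $\spt\mu\subseteq\bar B_{4s}(p)$.
\item If $\Gamma$ is finite, then $\mu=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
We can assume that the varifolds induced by $\Phi_k|_{U_k}$ and by $\Phi_k$ converge to $V$ and $V'\ge V$, respectively. For $X$ supported outside $\Gamma$, we use \eqref{ext} with $\xi:=X(\Phi_k)$ on $U_k$ and $\xi:=0$ elsewhere. As $\|G_k\|_{L^2}\to0$, it follows that $V$ has a mean curvature $H$ outside $\Gamma$, with $\int|H|^2\,d\mu\le\epsilon_0$. In the same way, $V'$ has mean curvature in $L^2$ on all of $\R^Q$. By Lemma \ref{vfd}, it remains to check that $\mu$ has lower density at least $\theta_0$ at $\mu$-a.e.\ point outside $\Gamma$.

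Fix $K\ge1$ and $\delta>0$. Let $Y_k$ be the set of points $p\in\Phi_k(U_k\setminus\col_{h_k}(\Phi_k))$ which satisfy \eqref{maximal} and $\dist(p,\Gamma)>\delta$. The measures $\lambda$ have bounded mass by \eqref{fg}, so Besicovitch's covering theorem gives
\[
\mu_k(Y_k)\ge\mu_k(\{\dist(\cdot,\Gamma)>\delta\})-C/K-\nu_k(\col_{h_k}(\Phi_k)).
\]
A subsequential Hausdorff limit $Y$ of the sets $\bar Y_k$ is thus disjoint from $\Gamma$ and has
\[
\mu(Y)\ge\mu(\{\dist(\cdot,\Gamma)>\delta\})-C/K .
\]
Since $\sqrt{h_k}\log h_k^{-1}\to0$, Proposition \ref{mono} gives $\mu(\bar B_r(p))\ge c_0r^2/8$ for all $p\in Y$ and all small $r$. We conclude by letting $K\to\infty$ and $\delta\to0$.
\end{proof}

\section{Asymptotic behavior on conformal disks}\label{disk.sec}

We write $\Sigma_k$ for $\Sigma$ with the conformal structure induced by $\Phi_k$, and $D_r(x)$ for disks in $\C$. The first half of the next proof follows \cite[Section 5]{pigati}.

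\begin{proposition}\label{disk}
Let $\psi_k:D_1\to\Sigma_k$ be conformal embeddings with $\alpha_k(\psi_k(D_1))\le\epsilon_0$. If $u_k:=\Phi_k\circ\psi_k$ converges weakly to $u$ in $W^{1,2}$, then it converges strongly in $W^{1,2}_{loc}$.
\end{proposition}

\begin{proof}
We identify $D_1$ with its image, so that $\nu_k=\frac12|\nabla u_k|^2\,dx$. Let $E\subset D_1$ be compact. We claim that
\begin{equation}\label{inmeasure}
\nu_k(E\cap\{|u_k-u|>4\delta\})\to0\quad\text{for every }\delta>0 .
\end{equation}
It is enough to show that every subsequence has a further subsequence with this property.

Cover $E$ with finitely many disks $D_\rho(x)$, with $x\in E$ and $\rho$ small, and consider one of them. By Fatou's lemma, there is $r\in(\rho,\sqrt\rho)$ such that along a subsequence
\[
r\int_{\de D_r(x)}|\nabla u_k|^2\le\frac{C}{\log\rho^{-1}} .
\]
If $\rho$ is small in terms of $\delta$, the curves $u_k(\de D_r(x))$ thus lie in a fixed ball $\bar B_{\delta/4}(p)$, along a further subsequence. Corollary \ref{quant}(a) gives
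\[
\nu_k(D_r(x)\cap\{|u_k-p|>2\delta\})\to0 .
\]
So the functions $(|u_k-p|-2\delta)^+$, which vanish on $\de D_r(x)$, tend to $0$ in $W^{1,2}(D_r(x))$. Hence $|u-p|\le2\delta$ a.e.\ on $D_r(x)$. Repeating this for each disk proves \eqref{inmeasure}.

Since $\M$ is bounded, we deduce that $\int_E|u_k-u|^2\,d\nu_k\to0$. Now take $\xi:=\eta(u_k-u)$ in \eqref{ext}, with $0\le\eta\in C^\infty_c(D_1)$. The term containing $f_k$ tends to $0$ by Cauchy--Schwarz. So does the term containing $G_k$, because the $L^2$ norm of $d\xi$ is conformally invariant and bounded. As $u_k\to u$ in $L^2$, we are left with $\int\eta\langle\nabla u_k,\nabla(u_k-u)\rangle\,dx\to0$, and the claim follows.
\end{proof}

\section{Degenerating conformal structures and concentration points}\label{deg.sec}

\subsection{Choice of the limit domain}

Let $\hat S$ be a compact nodal Riemann surface and let $S^*$ be the complement of its nodes. We say that closed Riemann surfaces $\Sigma_k$ \emph{converge} to $\hat S$ if there are continuous surjections $\kappa_k:\Sigma_k\to\hat S$ with the following properties. The preimage of each node is a circle, $\kappa_k$ is a diffeomorphism over $S^*$, and the complex structures induced on $S^*$ converge locally smoothly to that of $\hat S$.

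By the Deligne--Mumford compactness theorem (see \cite{hummel}), applied after marking three points, every sequence of connected surfaces of genus $\gamma$ has a convergent subsequence. The normalization of the limit has genus at most $\gamma$. Every small conformal disk in $S^*$ is a smooth limit of maps $\kappa_k\circ\psi_k$, with $\psi_k:D_1\to\Sigma_k$ conformal embeddings.

The next lemma is the usual bubble tree construction (compare \cite{parker,pigati}), stated for measures.

\begin{lemma}\label{tree}
Let $\Sigma_k$ be closed connected Riemann surfaces of genus $\gamma$, carrying absolutely continuous measures $\alpha_k$ of bounded mass, and let $\epsilon>0$. Along a subsequence, $\Sigma_k$ converges to a nodal surface in such a way that $\alpha:=\lim_k(\kappa_k)_*\alpha_k$ exists and all its atoms have mass less than $\epsilon$.
\end{lemma}

\begin{proof}
Start from any limit $\hat S$, and let $z$ be an atom of mass $a\ge\epsilon$. Fix a small neighborhood $W$ of $z$ with $\alpha(\bar W\setminus\{z\})<a/2$.

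Suppose first that $z\in S^*$. In conformal coordinates $\psi_k$ for $W$, let $D_{r_k}(x_k)$ be a smallest disk of $\alpha_k$-measure $a/2$. Then $r_k\to0$ and $x_k\to z$. We attach a sphere $\C\cup\{\infty\}$ to $\hat S$, identifying $\infty$ with $z$, and we use $\zeta\mapsto\psi_k(x_k+r_k\zeta)$ as coordinates on it. The surfaces $\Sigma_k$ converge also to this new nodal surface. The limit measure is unchanged away from $z$, and the new sphere has mass $a$. Its atoms in $\C$ have mass at most $a/2$, by minimality of $r_k$. The same holds for the node, because the closed unit disk has mass at least $a/2$.

Suppose now that $z$ is a node. Then $\kappa_k^{-1}(W)$ is conformally a cylinder $(0,L_k)\times S^1$. Let $\{\ell_k\}\times S^1$ divide its $\alpha_k$-measure into equal parts. By the choice of $W$, both $\ell_k$ and $L_k-\ell_k$ tend to infinity. We replace the node by a sphere, namely the limit of the cylinders centered at $\ell_k$, with a node at each end. The two new nodes have mass less than $3a/4$. To the other atoms of this sphere with mass at least $\epsilon$ we apply the first construction.

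In both cases, $z$ is replaced by atoms each of which has mass at most $3a/4$ or less than $\epsilon$. There are finitely many atoms of mass at least $\epsilon$ at each stage, so none is left after finitely many rounds.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{cpt}]
We apply Lemma \ref{tree} with $\alpha_k=|f_k|^2\nu_k$ and $\epsilon=\epsilon_0$. By Proposition \ref{disk}, a subsequence of $\Phi_k\circ\kappa_k^{-1}$ converges strongly in $W^{1,2}_{loc}(S^*)$ to a weakly conformal map $\Psi$. This map is bounded and has finite energy, so it is $W^{1,2}$ on the normalization $S$.

We claim that no area is lost at a node $z$, in the sense that
\begin{equation}\label{neck}
\limsup_{k\to\infty}\nu_k(\kappa_k^{-1}(W))\to0\quad\text{as the neighborhood $W$ shrinks to $z$}.
\end{equation}
On each of the two branches at $z$, and for $k$ large in terms of $\rho$, there is a circle of radius in $(\rho,\sqrt\rho)$ whose image has length at most $C(\log\rho^{-1})^{-1/2}$. If \eqref{neck} failed, a diagonal argument would give annuli $U_k\subset\Sigma$ with $\nu_k(U_k)$ bounded away from $0$, with $\alpha_k(U_k)\le\epsilon_0$, and with $\Phi_k(\de U_k)$ shrinking to at most two points. This contradicts Corollary \ref{quant}(b).

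Fix a conformal metric on $S$. On $S^*$, write $\nu_k=\beta_k^2\operatorname{vol}$ and $\nu_\Psi=\beta^2\operatorname{vol}$, with $\beta_k,\beta\ge0$. The strong convergence implies that
\[
\beta_kF(\Phi_k,\Pi_k)\to\beta F(\Psi,\Pi)\quad\text{in }L^2_{loc}(S^*)
\]
for every continuous $F$, the limit being $0$ where $\beta=0$. We can also assume that $\beta_kv_k$ converges weakly in $L^2$, and we write its limit as $\beta v$ on $\{\beta>0\}$. This gives \eqref{c1}, \eqref{c2} and \eqref{c3}, with $v$ in place of $H_\Psi$. Indeed, neighborhoods of the nodes contribute arbitrarily little to the first two, by \eqref{neck} and Cauchy--Schwarz.

In the same way we can pass to the limit in \eqref{ext}. In conformal coordinates on $S^*$ we get
\[
\Delta\Psi=\tfrac12|\nabla\Psi|^2f,\qquad f:=v+\operatorname{tr}_\Pi\ff^\M\in L^2(\nu_\Psi).
\]
The equation holds on all of $S$, since points have zero capacity and the right-hand side is integrable. We discard the components on which $\Psi$ is constant. By Proposition \ref{reg} below, $\Psi$ is a weak branched immersion, and the equation shows that $H_\Psi=v$.
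\end{proof}

\section{Regularity}\label{reg.sec}

\subsection{Time slices}

\begin{proposition}\label{reg}
Let $\Psi$ be a nonconstant, weakly conformal $W^{1,2}_{loc}$ map from a connected Riemann surface to $\R^Q$. Assume that $\Delta\Psi=\frac12|\nabla\Psi|^2f$ in conformal coordinates, with $|f||\nabla\Psi|\in L^2_{loc}$. Then $\Psi$ has locally all the properties in Definition \ref{wbi}.
\end{proposition}

\begin{proof}
\emph{Integrability.} Split $f=f^\top+f^\perp$ into its tangent and normal parts, and let $f':=f^\top+\frac12f^\perp$. By conformality,
\[
\Delta\Psi^i=\sum_j\Omega^i_j\cdot\nabla\Psi^j,\qquad\Omega^i_j:=f'^i\nabla\Psi^j-f'^j\nabla\Psi^i .
\]
The matrix $\Omega$ is antisymmetric and lies in $L^2_{loc}$. By the theorem of Rivi\`ere \cite{riv.cons}, in the form proved by Sharp--Topping \cite{st}, every $W^{1,2}$ solution of such a system is $W^{2,q}_{loc}$ for all $q<2$. Hence $Z:=\de_z\Psi$ belongs to $W^{1,3/2}_{loc}\subset L^6_{loc}$. Applying $\de_{\bar z}$ to the identity $Z\cdot Z=0$, we see that $\Delta\Psi$ is normal.

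\emph{Factorization.} We can write $\de_{\bar z}Z=\Lambda Z$ for a complex matrix $\Lambda\in L^2_{loc}$. We restrict to a small disk $D$ centered at $0$ and extend $\Lambda$ by zero, so that $\|\Lambda\|_{L^2(\C)}$ is small. The Cauchy transform $\mathcal T$ maps $L^{3/2}(\C)$ to $L^6(\C)$, and $\nabla\mathcal T$ is bounded on $L^{3/2}$. By contraction, we can solve
\[
A=I+\mathcal T(\Lambda A),\qquad B=I-\mathcal T(B\Lambda)
\]
with $A-I,B-I\in L^6$ and $\nabla A,\nabla B\in L^{3/2}$. The matrix $BA-I$ is entire and belongs to $L^3+L^6$, so $BA=I$. Likewise, $BZ$ is holomorphic on $D$.

In particular, if $Z$ vanishes on an open subset of $D$, then it vanishes on $D$. By connectedness this would make $\Psi$ constant. So, on a smaller disk, $Z=z^bAg$ with $g$ holomorphic and nowhere zero.

\emph{The Gauss map.} Approximate $\Lambda$ in $L^2$ by matrices $\Lambda_j\in C^\infty_c(D)$. The corresponding $A_j$ and $B_j$ are smooth and converge to $A$ and $B$ in the above norms. Set $N_j:=A_jg/|A_jg|$. Since $|A_jg|^{-1}\le|B_j|/|g|$, the gradients $\nabla N_j$ are bounded in $L^1_{loc}$.

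Let $\pi_j$ be the Hermitian projection onto $N_j^\perp$. From $\de_{\bar z}(A_jg)=\Lambda_jA_jg$ we get $|\pi_j\de_{\bar z}N_j|\le|\Lambda_j|$. As $|N_j|=1$, the components of $\de_zN_j$ and $\de_{\bar z}N_j$ along $N_j$ have the same modulus. Thus, for any cut-off function $\eta$,
\[
\int\eta\big(|\pi_j\de_zN_j|^2-|\pi_j\de_{\bar z}N_j|^2\big)=\int\eta\big(|\de_zN_j|^2-|\de_{\bar z}N_j|^2\big)\le C\int|\nabla\eta||\nabla N_j| .
\]
In the last step we integrated by parts, using that $|\de_zN_j|^2-|\de_{\bar z}N_j|^2$ is the sum of the Jacobians of the components of $N_j$. So $\pi_j\nabla N_j$ is bounded in $L^2_{loc}$, and the matrices $N_jN_j^*$ are bounded in $W^{1,2}_{loc}$. Their limit $ZZ^*/|Z|^2$ is therefore $W^{1,2}_{loc}$. Its imaginary part is a constant multiple of the Gauss map.

\emph{The conformal factor.} The rest is the classical argument of \cite{ms,helein}. On a disk where the Gauss map has small energy, H\'elein's lifting theorem \cite[Chapter 5]{helein} gives a positive orthonormal tangent frame $\epsilon_1,\epsilon_2\in W^{1,2}$ such that $\langle d\epsilon_1,\epsilon_2\rangle$ is coclosed. We write this form as $*d\lambda$. Then $\Delta\lambda$ is a sum of Jacobians of $W^{1,2}$ maps, so $\lambda\in C^0\cap W^{1,2}$ locally, by Wente's lemma.

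Write $Z=\varphi(\epsilon_1-i\epsilon_2)$. Since $\de_{\bar z}Z$ is normal,
\[
0=\tfrac12\de_{\bar z}Z\cdot(\epsilon_1+i\epsilon_2)=\de_{\bar z}\varphi+i\varphi\langle\de_{\bar z}\epsilon_1,\epsilon_2\rangle=\de_{\bar z}\varphi-\varphi\,\de_{\bar z}\lambda .
\]
Hence $e^{-\lambda}\varphi$ is holomorphic, and it is not identically zero. It follows that $Z$ is locally in $L^\infty\cap W^{1,2}$ and that $|Z|$ has the required form.
\end{proof}

\subsection{Tangent flows and the limit at infinity}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Seen in $\R^Q$, our flow is a Brakke flow with a bounded forcing term. We use the following consequences of Huisken's monotonicity formula \cite{ilm.sing,white.strat}. The parabolic rescalings defining a tangent flow have locally bounded area. They converge at every negative time to a self-similar flow. The integral of $|H+y^\perp/(2|\tau|)|^2$ over compact subsets of $\{\tau<0\}$ tends to $0$.

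Choosing a generic time $\tau<0$ and dilating, we obtain weak branched immersions $\Psi_j:S_j\to\R^Q$ of genus at most $\gamma_0$, with $\mu_{\Psi_j}$ converging to the slice at time $-1$. Their mean curvatures $f_j$ in $\R^Q$ satisfy
\begin{equation}\label{shrink}
\int_{\Psi_j^{-1}(B_{R+3})}|f_j+\Psi_j^\perp/2|^2\,d\nu_{\Psi_j}\to0 .
\end{equation}
Let $\alpha_j$ now be the restriction of $(1+|f_j|^2)\nu_{\Psi_j}$ to $\Psi_j^{-1}(B_{R+3})$, which has bounded mass. For $U\subseteq S_j$ open, we apply Lemma \ref{vfd}(a) to $\Psi_j|_U$, with $\Gamma:=\Psi_j(\de U)\cup(\Psi_j(S_j)\setminus B_{R+3})$. This gives $\epsilon\in(0,\epsilon_0)$ such that
\begin{equation}\label{near}
\alpha_j(U)\le\epsilon\quad\Longrightarrow\quad\Psi_j(U)\cap\bar B_{R+1}\subseteq\{\dist(\cdot,\Psi_j(\de U))\le\tfrac1{10}\}.
\end{equation}
In particular, only boundedly many components of $S_j$ reach $B_R$. We discard the others and apply Lemma \ref{tree} to the remaining ones, obtaining a limit $\hat S$.

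Each $z\in\hat S$ has neighborhoods $W_z\Subset W_z'$ such that, for large $j$, the set $\kappa_j^{-1}(W_z')$ lies in a disk or annulus $U_{j,z}$ with $\alpha_j(U_{j,z})\le\epsilon$. Selecting its boundary as in the proof of \eqref{neck}, we can require that the part of the curves $\Psi_j|_{\de U_{j,z}}$ in $B_{R+3}$ have length at most $\frac1{10}$. By \eqref{near}, the set $\Psi_j(U_{j,z})\cap\bar B_{R+1}$ is then covered by two sets of diameter at most $\frac3{10}$. Being connected, $\Psi_j(U_{j,z})$ is either contained in $B_{R+1}$ or disjoint from $B_R$.

Cover $\hat S$ with finitely many sets $W_z$. Along a subsequence, the alternative does not depend on $j$. Let $O\Subset O'$ be the unions of the sets $W_z$ and $W'_z$ for which the first alternative holds. Over $O'$, equation \eqref{ext} holds with $G=0$, and the areas and the $L^2$ norms of $f_j$ are bounded. Corollary \ref{quant} holds there too, because the limit varifolds are integral outside $\Gamma$ by Allard's compactness theorem \cite{allard}. These are the only ingredients of Proposition \ref{disk} and of \eqref{neck}.

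Hence the maps $\Psi_j$ converge locally on $O'$ to a map $\Psi$, strongly and with no loss of area at the nodes. By \eqref{shrink},
\[
\Delta\Psi=-\tfrac14|\nabla\Psi|^2\Psi^\perp=-\tfrac14|\nabla\Psi|^2\Psi+\tfrac12\sum_i\langle\Psi,\de_i\Psi\rangle\de_i\Psi .
\]
On the normalization, $\Psi$ is locally Lipschitz by Proposition \ref{reg}, and hence smooth. Nothing outside $O$ is mapped into $B_R$. So the restriction of $\Psi$ to the preimage of $B_R$, with its constant components removed, is proper and induces the limit measure in $B_R$.

(b) If the classical flow exists for all time, (ii) gives slices with $\int|H|^2\to0$ along some $t_j\to\infty$. For a smooth immersion, testing \eqref{v.def} against $v$ shows that $\D_h\le\int|H|^2$, and $\col_h$ is empty for small $h$. So Theorem \ref{cpt} applies to these slices, with $\D_{h_j}\to0$.

Otherwise, after the last restart, the flow is given by Proposition \ref{flow} with $\gamma=\lim_{t\to\infty}\gamma(t)$. In the notation of its proof, $\liminf_kd_k$ is integrable on $[0,\infty)$. We can thus choose $t_j\to\infty$ and $k_j\to\infty$ such that $d_{k_j}(t_j)\to0$ and the pair induced by $\Phi^{h_{k_j}}(t_j)$ is weakly asymptotic to $(\mu_{t_j},T_{t_j})$. Again Theorem \ref{cpt} applies.

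In both cases, the limit has $H_\Psi=0$ by \eqref{c3}. It is a Lipschitz, weakly conformal harmonic map, and hence a smooth branched minimal immersion.
\end{proof}

\appendix
\section{A lemma on varifolds}

\begin{lemma}\label{vfd}
Given $\theta_0>0$, there are $\epsilon_0,c>0$, depending also on $Q$, with the following property. Let $\Gamma\subset\R^Q$ be compact and let $V$ be a compactly supported $2$-varifold with weight $\mu$. Assume that, outside $\Gamma$, the lower density of $V$ is at least $\theta_0$ at $\mu$-a.e.\ point and $V$ has a mean curvature $H$ with $\int|H|^2\,d\mu\le\epsilon_0$. Then:
\begin{enumerate}[label=\upshape(\alph*)]
\item $\mu(B_r(q))\ge cr^2$ for all $q\in\spt\mu$ and $r\le\dist(q,\Gamma)$;
\item if $\Gamma\subseteq\bar B_s(p)$, then $\spt\mu\subseteq\bar B_{4s}(p)$;
\item if $\Gamma$ is finite and $V\le V'$, for a varifold $V'$ with mean curvature in $L^2$ near $\Gamma$, then $V=0$.
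\end{enumerate}
\end{lemma}

\begin{proof}
(a) Outside $\Gamma$, the varifold is rectifiable \cite{allard} and satisfies the Michael--Simon inequality \cite[Section 18]{simon}:
\[
\Big(\int\eta^2\,d\mu\Big)^{1/2}\le C\int(|\nabla\eta|+|H|\eta)\,d\mu\quad\text{for }0\le\eta\in C^1_c(\R^Q\setminus\Gamma).
\]
For small $\epsilon_0$ the last term can be absorbed. Radial test functions then give $\mu(B_r(q))^{1/2}\le C\frac{d}{dr}\mu(B_r(q))$ for a.e.\ $r<\dist(q,\Gamma)$, and we integrate.

(b) Let $R$ be the maximum of $|q-p|$ on $\spt\mu$, and suppose that $R>4s$. Let $\eta$ be a smooth nondecreasing function of $|y-p|$, equal to $0$ near $\bar B_s(p)$ and to $1$ outside $B_{R/2}(p)$. By (a), we have $\int\eta\,d\mu\ge cR^2/4$. On the other hand, the vector field $\eta\,(y-p)$ has divergence at least $2\eta$ on every plane, so that
\[
2\int\eta\,d\mu\le R\int|H|\eta\,d\mu\le R\sqrt{\epsilon_0}\Big(\int\eta\,d\mu\Big)^{1/2}.
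\]
These two bounds are incompatible once $\epsilon_0<c$.

(c) Given $p\in\Gamma$, let $\Theta(s):=s^{-2}\|V'\|(B_s(p))$. For $s<r$ with $r$ small, the monotonicity formula \cite[Section 40]{simon} and Cauchy--Schwarz give
\[
\Theta(s)\le\Theta(r)+C\int_s^r\Theta(\rho)^{1/2}\,\frac{d\rho}{\rho}.
\]
Hence $\Theta(s)=O(\log^2s)$, and in particular $\mu(B_s(p))=o(s)$. Cutting off a vector field at scale $s$ around $\Gamma$ and letting $s\to0$, we see that $V$ satisfies the assumptions with $\Gamma=\emptyset$. Then (b) applies to every ball, and so $V=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{allard} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{bk} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem{bansch} E. B\"ansch, \emph{Finite element discretization of the Navier--Stokes equations with a free capillary surface}, Numer. Math. 88 (2001).
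\bibitem{bmn} G. Bellettini, C. Mantegazza and M. Novaga, \emph{Singular perturbations of mean curvature flow}, J. Differential Geom. 75 (2007).
\bibitem{brakke} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem{chen} Jingwen Chen, \emph{Genus increase in closed mean curvature flows}, arXiv:2610.35000.
\bibitem{cl} Jingyi Chen and Y. Li, \emph{Bubble tree of branched conformal mappings and applications to the Willmore functional}, Amer. J. Math. 136 (2014).
\bibitem{ccs} O. Chodosh, K. Choi and F. Schulze, \emph{Mean curvature flow with generic initial data II}, arXiv:2302.08409.
\bibitem{dziuk} G. Dziuk, \emph{An algorithm for evolutionary surfaces}, Numer. Math. 58 (1991).
\bibitem{helein} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.
\bibitem{hummel} C. Hummel, \emph{Gromov's compactness theorem for pseudo-holomorphic curves}, Birkh\"auser, 1997.
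\bibitem{ilm.ell} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
\bibitem{ilm.sing} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces} (1995), arXiv:2601.21133.
\bibitem{kt} L. Kim and Y. Tonegawa, \emph{On the mean curvature flow of grain boundaries}, Ann. Inst. Fourier 67 (2017).
\bibitem{kl} E. Kuwert and Y. Li, \emph{$W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$}, Comm. Anal. Geom. 20 (2012).
\bibitem{lss} J. Lotay, F. Schulze and G. Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv:2208.11054.
\bibitem{ms} S. M\"uller and V. \v Sver\'ak, \emph{On surfaces of finite total curvature}, J. Differential Geom. 42 (1995).
\bibitem{parker} T. H. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. 44 (1996).
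\bibitem{pigati} A. Pigati, \emph{The viscosity method for min-max free boundary minimal surfaces}, Arch. Ration. Mech. Anal. 244 (2022).
\bibitem{riv.cons} T. Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. 168 (2007).
\bibitem{riv.minmax} T. Rivi\`ere, \emph{A viscosity method in the min-max theory of minimal surfaces}, Publ. Math. IH\'ES 126 (2017).
\bibitem{rt} M. Rupflin and P. Topping, \emph{Global weak solutions of the Teichm\"uller harmonic map flow into general targets}, Anal. PDE 12 (2019).
\bibitem{st} B. Sharp and P. Topping, \emph{Decay estimates for Rivi\`ere's equation, with applications to regularity and compactness}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{simon} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{stuton} S. Stuvard and Y. Tonegawa, \emph{On the existence of canonical multi-phase Brakke flows}, Adv. Calc. Var. 17 (2024).
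\bibitem{white.strat} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).
\bibitem{white.genus} B. White, \emph{The genus-decreasing property of mean curvature flow, I}, arXiv:2601.13787.
\end{thebibliography}

\end{document}
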